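\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title[Local Rational and Ruled Surfaces]
{Free Fields, Bethe Roots, and the Local Gromov--Witten Theory of Rational and Ruled Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

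\begin{abstract}
We prove a closed formula for the Gromov--Witten partition function of the
canonical bundle of any rational or ruled surface, in all genera and all curve
classes. The surface need not be toric or Fano: it may be the plane blown up at
any number of points, or any blowup of a ruled surface over a curve of any genus.
In each degree over the base the answer is a finite sum over the solutions of
explicit Bethe equations, one for each pair of partitions. Iqbal's formula for
toric Fano surfaces, proved by Zhou, is a limiting case.
\end{abstract}
\maketitle

\section{Introduction}

The duality between Chern--Simons theory and topological strings predicts exact
formulas for Gromov--Witten invariants in all genera. A basic example is the
canonical bundle $K_X$ of a toric Fano surface. Let $l_i$ be the invariant curves
of $X$ in cyclic order, and let $s_i=l_i^2$. Following Aganagic, Mari\~no and Vafa
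\cite{AMV}, Iqbal \cite{Iqb} conjectured that the partition function is
\begin{equation}\label{eqn:Iqbal}
Z=\sum_{\{\nu_i\}}\prod_i \cW_{\nu_{i-1},\nu_i}\,q^{s_i\kappa_{\nu_i}/2}
\big((-1)^{s_i}t^{l_i}\big)^{|\nu_i|},\qquad q=e^{\sqrt{-1}\lambda},
\end{equation}
where the $\nu_i$ are partitions and $\cW_{\mu,\nu}$ is the leading term of a
Hopf link invariant. Zhou \cite{Zho2} gave the conjecture this uniform shape and
proved it, using localization, free bosons, and the Hodge integral formula of
\cite{Zho1,LLZ}. Our aim is to compute $Z$ without either hypothesis on $X$.

The theory of the topological vertex \cite{AKMV,LLLZ,MOOP} extends
\eqref{eqn:Iqbal} to all toric Calabi--Yau threefolds. Konishi and Minabe
\cite{KM} reached the del Pezzo surfaces of degree at least three by deforming
them to nef toric surfaces. Vertex formulas for ruled surfaces and for other
del Pezzo surfaces have been proposed in physics \cite{DFS,DF,BCL}.
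The vertex uses a torus that preserves the holomorphic volume form. For a general
surface the moduli spaces of maps to $K_X$ are not compact, and the answer depends
on the torus. The invariants that are defined for every $X$, and are constant
under deformations of $X$, come from the torus scaling the fibers of $K_X$, which
does not preserve the volume form. For these invariants \eqref{eqn:Iqbal} is false
in general, even when $X$ is toric (see \S\ref{sec:F3}). The equivariant theory of
\cite{MOOP} gives an algorithm for them on toric surfaces, and hence on rational
surfaces. We know of no earlier closed formula that covers the rational surfaces
with $K_X^2<0$ or the blowups of irrational ruled surfaces.

Let $X$ be a $\bP^1$-bundle of degree $d$ over a curve of genus $h$, blown up $r$
times. We show that the part of $Z$ of degree $k$ over the base, with the fiber
classes divided out, is the value at $c=0$ of the rational function
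$$\sum_{y}\left(\frac{(q-2+q^{-1})^{k}\Hess(y)}{\Phi(y)^2}\right)^{h-1}
\prod_{i=1}^k\Big((-y_i)^{-d}\prod_{l=1}^r(1-x_ly_i)\Big)$$
(Theorem \ref{thm:Main}). Here $Q,x_1,\dots,x_r$ record the curve class,
\begin{equation}\label{eqn:Phi}
\Phi=\Delta(y)\prod_{i=1}^k\frac{y_i}{(y_i-1)(y_i-Q)},\qquad
\Delta(y)=\prod_{i<j}\frac{(y_i-y_j)^2}{(y_i-qy_j)(y_i-q^{-1}y_j)},
\end{equation}
the sum runs over the solutions of $y_i\partial_{y_i}\log\Phi=c$, and $\Hess$ is
the Hessian determinant of $\log\Phi$ in the variables $\log y_i$. There is no
restriction on $h$, $d$, $r$ or $k$. The parameter $c$ is a ratio of equivariant
weights. As $c\to\infty$ the solutions collapse onto the boxes of two partitions,
and for toric Fano surfaces we get back \eqref{eqn:Iqbal}. The theorem covers the
surfaces of Kodaira dimension $-\infty$. Our method needs a ruling, and we prove
nothing about other surfaces.

The proof has three ingredients. The first is the topological field theory of
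Bryan and Pandharipande \cite{BP}, in the version for $T^*\bP^1$ studied by Maulik
\cite{Mau}, who computed the operator $H$ of multiplication by a divisor.
The second is the observation that blowing up a point is multiplication by a ratio
of two relative partition functions which do not depend on the torus, so that the
vertex computes them. The third is the diagonalization of $H$. Our eigenvectors
are the weight functions of Schechtman and Varchenko \cite{SV,MaV} for
$\mathfrak{gl}_\infty$, summed over shifts of the Dynkin diagram as in the
cyclotomic Gaudin model \cite{VY}. Their norm formula is modelled on \cite{MuV}.
Maulik's solution of the theory assumes a nondegeneracy hypothesis. We avoid it by
proving that the characteristic polynomial of $H$ is irreducible, which also shows
that the Bethe equations have enough solutions.

Our equations are a degeneration of those of quantum toroidal $\mathfrak{gl}_1$
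\cite{FJMM}. Sums of this shape are familiar in gauge theory \cite{NS}, and
Schimpf \cite{Sch} has expressed the stable pair theory of local curves by a
different system of Bethe roots.

In Section \ref{sec:Boson} we define $H$ and prove the irreducibility.
Section \ref{sec:Forests} develops identities for sums over colored forests, which
are used in Section \ref{sec:Bethe} to diagonalize $H$.
Section \ref{sec:Degeneration} contains the geometry. The main theorem is stated
and proved in Section \ref{sec:Main}, and Section \ref{sec:Examples} gives
examples.

\section{A System of Two Free Bosons}\label{sec:Boson}

\subsection{Bosons and fermions}
Let $\Lambda$ be the ring of symmetric functions. For $m>0$ put $\beta_{-m}=p_m$
and $\beta_m=m\,\partial/\partial p_m$. Write $[m]=q^{m/2}-q^{-m/2}$. For a
partition $\mu$, let $\mu'$ be its transpose, let $\ct(\square)=j-i$ be the content
of the box $(i,j)$, and put
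$$\kappa_\mu=2\sum_{\square\in\mu}\ct(\square),\qquad
\phi_\mu(q)=\sum_{\square\in\mu}q^{\ct(\square)}.$$
The specialization $q^{\mu+\rho}=(q^{\mu_i-i+1/2})_{i\ge1}$ is given by
\begin{equation}\label{eqn:pm}
p_m(q^{\mu+\rho})=[m]^{-1}+[m]\,\phi_\mu(q^m).
\end{equation}
One has the hook formula
$s_\mu(q^\rho)=q^{\kappa_\mu/4}/\prod_{\square\in\mu}[\mathrm{hook}(\square)]$,
and by \cite{Zho1},
\begin{equation}\label{eqn:W}
\cW_{\mu,\nu}:=s_\mu(q^\rho)s_\nu(q^{\mu+\rho})
=q^{(\kappa_\mu+\kappa_\nu)/2}\sum_\xi s_{\mu'/\xi}(q^\rho)s_{\nu'/\xi}(q^\rho).
\end{equation}

Let $M(\mu)=\{\mu_i-i+\frac12:i\geq1\}\subset\bZ+\frac12$. The matrix units
$E_{s,s'}$ of $\mathfrak{gl}_\infty$ act on Schur functions as follows. For
$s\ne s'$, the operator $E_{s,s'}$ replaces $s'\in M(\mu)$ by $s\notin M(\mu)$,
with a factor $-1$ for each element of $M(\mu)$ strictly between them, and gives
zero if this is impossible. The operator $E_{s,s}$ is $1$ if $s\in M(\mu)$ and $0$
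otherwise. The boson-fermion correspondence (see e.g.\ \cite{OP}) says that
$\beta_l=\sum_sE_{s-l,s}$ for $l\neq0$, and that for $j\ne0$,
\begin{equation}\label{eqn:BF}
\frac1{[j]}:\exp\Big(\sum_{m\ne0}\frac{[jm]}{m}\beta_mz^m\Big):\;
=\sum_{l\in\bZ}z^l\cE_l(j).
\end{equation}
Here $\cE_l(j)=\sum_sq^{j(s-l/2)}E_{s-l,s}$ for $l\ne0$, and $\cE_0(j)$ multiplies
$s_\mu$ by $[j]^{-1}+[j]\phi_\mu(q^j)$.

\subsection{The operator $H$}
Fix $k\ge1$. Let $\cF_k\subset\Lambda\otimes\Lambda$ be spanned by the vectors
$|\mu,\nu\rangle=s_\mu\otimes s_\nu$ with $|\mu|+|\nu|=k$. Let $(\;,\;)$ be the
bilinear form for which they are orthonormal, and let $*$ denote the transpose.
Superscripts $1,2$ refer to the two factors. Put
$D|\mu,\nu\rangle=|\nu|\,|\mu,\nu\rangle$ and
\begin{equation}\label{eqn:Hboson}
\begin{split}
H={}&cD+\sum_{m>0}\beta^1_{-m}\beta^2_m\\
&-\sum_{j\ge1}\frac{Q^j}{[j]^2}\Big(\mathrm{Coeff}_{z^0}
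:\exp\Big(\sum_{m\ne0}\frac{[jm]}m(\beta^2_m-\beta^1_m)z^m\Big):-1\Big).
\end{split}
\end{equation}
Define integers $n_m=n_m(\mu,\nu)$, also regarded as diagonal operators, by
\begin{equation}\label{eqn:nm}
\sum_{m\in\bZ}n_mq^m=\phi_\mu(q^{-1})+\phi_\nu(q)+[1]^2\phi_\mu(q^{-1})\phi_\nu(q),
\end{equation}
and put
$$\Omega^\pm_m=\sum_{\pm(s-s')>0}E_{s,s'}\otimes E_{s'+m,s+m}.$$
The operator $\Omega_m^+$ moves boxes from $\nu$ to $\mu$, and
$\Omega^-_m=(\Omega_m^+)^*$. The second term of \eqref{eqn:Hboson} is
$\sum_m\Omega_m^+$. By \eqref{eqn:BF}, the coefficient of $Q^j$ is
$$[j]^{-2}+\sum_l\cE_{-l}(-j)\otimes\cE_l(j)=\sum_mq^{jm}(\Omega_m^++\Omega_m^--n_m).$$
Hence
\begin{equation}\label{eqn:H}
H=cD+\sum_{m\in\bZ}\frac{\Omega^+_m+Qq^m(\Omega^-_m-n_m)}{1-Qq^m}.
\end{equation}
The sum is finite on $\cF_k$, so $H$ is a matrix over the field $\bQ(c,q,Q)$.

Expand $p_1(q^{\mu'+\rho})p_1(q^{\nu+\rho})=\sum_{s'\notin M(\mu),\,s\in M(\nu)}q^{s-s'}$
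in powers of $q^{-1}$ and compare with \eqref{eqn:pm}. This gives
$$n_m=\#\big((M(\nu)-m)\setminus M(\mu)\big)\qquad(m\ge0).$$
So the largest $m$ with $n_m\ne0$ is $m^*=\mu'_1+\nu_1-1$, and $n_{m^*}=1$. We have
$0\le m^*\le k-1$, with $m^*=k-1$ exactly when $\mu$ is a column and $\nu$ is a row
(either may be empty). Also $\sum_mn_m=k$. Write $n_{>m}=\sum_{j>m}n_j$. For
$m\ge-1$ this vanishes if and only if $m\ge m^*$.

\subsection{Irreducibility}

\begin{lemma}\label{lm:Irreducible}
The polynomial $\det(\zeta-H|_{\cF_k})$ is irreducible over $\bQ(c,q,Q)$.
\end{lemma}

\begin{proof}
Let $P(\zeta)$ be a monic irreducible factor, and put $u_m=Qq^m$. The entries of
$H$ lie in the local ring of $\bQ(c)[u_m^{-1},u_{m+1}]$ at the origin. This ring is
integrally closed with fraction field $\bQ(c,q,Q)$, so it contains the coefficients
of $P$. Let $R_m$ be the value of $P$ at that origin. Let $P_m$ and $H_m$ be
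obtained from $P$ and $H$ by setting $q=0$ with $u=u_m$ fixed. Then
$$P_m|_{u=0}=R_{m-1},\qquad P_m|_{u=\infty}=R_m,$$
$$H_m=cD+k-n_{>m-1}+\frac{\Omega^+_m+u(\Omega^-_m-n_m)}{1-u}
+\sum_{j>m}\Omega^+_j-\sum_{j<m}\Omega^-_j.$$
The last two sums strictly lower $\frac12(\kappa_\mu+\kappa_\nu)-m|\nu|$, and the
other terms preserve it. So we may drop these sums without changing the
characteristic polynomial.

Take $m\geq0$ and put $M_1=M(\mu)$, $M_2=M(\nu)-m$. The remaining operator splits
into blocks on which $M_1\cap M_2$ and $M_1\cup M_2$ are constant, and so is
$n_m$. Each block is triangular at $u=0$, with diagonal entries
$\alpha=c|\nu|+k-n_{>m-1}$, and at $u=\infty$, with diagonal entries
$\alpha+n_m=c|\nu|+k-n_{>m}$.

A block with $n_m=0$ has size one and does not depend on $u$. In a block with
$n_m=1$ the members are indexed by the elements $s$ of the symmetric difference
$\Sigma$ of $M_1$ and $M_2$, through $M_2\setminus M_1=\{s\}$. Listing them in
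increasing order, $\Omega^+_m+\Omega^-_m-n_m$ has entries $-(-1)^{i-j}$, and so it
has rank one. Hence $1-u$ times the characteristic polynomial of the block is
linear in $u$, and must be
\begin{equation}\label{eqn:Block}
\prod_{s\in\Sigma}(\zeta-\alpha_s)-u\prod_{s\in\Sigma}(\zeta-\alpha_s-1).
\end{equation}
The $\alpha_s$ have distinct coefficients of $c$. So the two products are coprime,
and \eqref{eqn:Block} is irreducible.

Call a root of $R_m$ \emph{full} if it lies in $k+\bZ c$. No root of $R_{-1}$ is
full, and every root of $R_{k-1}$ is. Let $m\ge0$ be least such that all roots of
$R_m$ are full. Then $R_{m-1}\ne R_m$, so $P_m$ has a monic irreducible factor that
depends on $u$. It divides the characteristic polynomial of a block, and this block
has a member with $n_{>m}=0$. Therefore $n_m=1$ on the block. By irreducibility of
\eqref{eqn:Block}, every member has $n_{>m}=0$. This means that $M_1\cap M_2$ lies
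below every $s\in\Sigma$, and the complement of $M_1\cup M_2$ lies above every
$s\in\Sigma$. Thus $M_1\cap M_2$ and $M_1\cup M_2$ are half-lines, $\mu$ is a column,
$\nu$ is a row, and $m=m^*=k-1$.

For $m=k-1$ the pairs consisting of a column and a row form a single block, and no
other block depends on $u$. Its characteristic polynomial divides
$\det(\zeta-H_{k-1})$ exactly once, and we have shown that it divides $P_{k-1}$ for
every irreducible factor $P$. So there is only one factor.
\end{proof}

\section{Combinatorics of Colored Forests}\label{sec:Forests}

\subsection{Forests and chains}
A \emph{forest} $\Gamma$ consists of two trees with roots $o_1,o_2$, whose other
vertices form a decomposition $I_1\sqcup I_2=\{1,\dots,k\}$. The parent of $i$ is
denoted by $i^-$. A \emph{chain} is a forest whose trees are paths starting at the
roots. A \emph{coloring} assigns an integer $a_i$ to each $i$. For a colored forest
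put $\eta_i=q^{-a_i}y_i$, $\eta_{o_1}=1$, $\eta_{o_2}=Q$, and
$$\omega_\Gamma=\prod_{i=1}^k\frac{\eta_i}{\eta_i-\eta_{i^-}},\qquad
\omega^\vee_\Gamma=\prod_{i=1}^k\frac{\eta_{i^-}}{\eta_i-\eta_{i^-}}.$$
Inverting all the $\eta$'s turns $\omega_\Gamma$ into $(-1)^k\omega_\Gamma^\vee$.
We have
\begin{equation}\label{eqn:Tree}
\omega_\Gamma=\sum_\pi\omega_\pi,\qquad\omega^\vee_\Gamma=\sum_\pi\omega^\vee_\pi,
\end{equation}
summed over the chains with the same $I_1,I_2$ and colors in which each vertex comes
after its parent in $\Gamma$. This follows by induction on removing a leaf, because
the sum over the positions of the leaf telescopes.

For a colored chain $\pi$, let $\Res_\pi F$ be the iterated residue of
$F\prod_i dy_i/y_i$, taken at $\eta_i=1$ in order along the first path and then at
$\eta_j=Q$ in order along the second. Then
$\Res_\pi\omega_{\pi'}=\Res_\pi\omega^\vee_{\pi'}=\delta_{\pi\pi'}$.

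The operator $f_a=E_{a+1/2,a-1/2}$ adds a box of content $a$. Put $e_a=f_a^*$ and
$A(m)=2\delta_{m,0}-\delta_{|m|,1}$. Then $[e_a,f_b]=0$ for $a\neq b$, and
\begin{equation}\label{eqn:Weight}
[e_a,f_a]\,f_{b_l}\cdots f_{b_1}1=
\Big(\delta_{a,0}-\sum_iA(a-b_i)\Big)f_{b_l}\cdots f_{b_1}1.
\end{equation}
Let $|\pi\rangle\in\cF_k$ be obtained from $1\otimes1$ by applying the $f_{a_i}$ in
order along the two paths of $\pi$, one path to each factor. Define the finite sums
$$\Psi(y)=\sum_\pi\omega_\pi|\pi\rangle,\qquad
\Psi^\vee(y)=\sum_\pi\omega^\vee_\pi|\pi\rangle$$
over all colored chains.

These vectors have poles only along $y_i=qy_j$, $y_i=1$ and $y_i=Q$. Indeed,
exchanging adjacent vertices $i,j$ of a path reverses the residue of $\omega_\pi$ or
$\omega_\pi^\vee$ along $\eta_i=\eta_j$, and it preserves $|\pi\rangle$ unless
$|a_i-a_j|=1$. Moreover $|\pi\rangle=0$ unless the children of the roots have
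color $0$.

\subsection{Moving branches between the trees}
Fix $m\in\bZ$ and put $u=Qq^m$. For a colored chain, let $i$ run over
$I_1\cup\{o_1\}$ and $j$ over $I_2\cup\{o_2\}$. Put $\xi_i=\eta_i$, $\xi_j=q^m\eta_j$,
and
$$\gamma_{ij}=A(a_i+m-a_j),\quad\gamma_{o_1j}=-\delta_{a_j,m},\quad
\gamma_{io_2}=-\delta_{a_i,-m},\quad\gamma_{o_1o_2}=0.$$
By \eqref{eqn:nm}, $n_m|\pi\rangle=-\sum_{i,j}\gamma_{ij}|\pi\rangle$. Sorting the
factors of \eqref{eqn:Phi} gives, for any colored chain,
\begin{equation}\label{eqn:Split}
\Phi=\frac{\Delta(y_{I_1})}{\prod_{i\in I_1}(y_i-1)}\cdot
\Delta(y_{I_2})\prod_{j\in I_2}\frac{-y_j}{y_j-Q}\cdot
\prod_{m\in\bZ}\prod_{i,j}\Big(1-\frac{\xi_j}{\xi_i}\Big)^{\gamma_{ij}}.
\end{equation}
For a function $R(\xi,\xi')$ write
$$\Psi_m[R]=\sum_\pi\omega_\pi|\pi\rangle\sum_{i,j}\gamma_{ij}R(\xi_i,\xi_j),$$
and define $\Psi_m^\vee[R]$ in the same way.

\begin{lemma}\label{lm:Exchange}
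We have
\begin{align*}
\frac{\Omega_m^-+u(\Omega_m^+-n_m)}{1-u}\,\Psi&=\Psi_m\Big[\frac{\xi'}{\xi-\xi'}\Big],\\
\frac{\Omega_m^++u(\Omega_m^--n_m)}{1-u}\,\Psi^\vee&=\Psi_m^\vee\Big[\frac{\xi'}{\xi-\xi'}\Big].
\end{align*}
\end{lemma}

\begin{proof}
We will show that
\begin{equation}\label{eqn:Exchange}
\Omega^-_m\Psi=\Psi_m\Big[\frac{\xi'-u}{\xi-\xi'}\Big],\qquad
\Omega^+_m\Psi=\Psi_m\Big[\frac{1-\xi}{\xi-\xi'}\Big].
\end{equation}
Put $b_i=a_i$ on $I_1$ and $b_j=a_j-m$ on $I_2$, so that $\xi_l=q^{-b_l}y_l$ for all
$l$. We prove \eqref{eqn:Exchange} with both sides restricted to the chains with a
given $(b_1,\dots,b_k)$, as an identity in the independent variables
$\xi_1,\dots,\xi_k,u$. Inverting these variables gives the corresponding identities
for $\Psi^\vee$. The lemma then follows by taking linear combinations with
$n_m\Psi=-\Psi_m[1]$ and $n_m\Psi^\vee=-\Psi^\vee_m[1]$.

The two identities differ by exchanging the roles of the trees, so consider the
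first. We use induction on $k$, the case $k=0$ being trivial. Let $V$ be the
difference of the two sides. The numerator $\xi_j-u$ is the sum of the denominators
of $\omega_\pi$ along the path from $j$ to $o_2$. Hence
$\omega_\pi(\xi_j-u)/(\xi_i-\xi_j)$ is a sum of terms $\pm\omega_\Gamma$, where
$\Gamma$ is obtained by deleting an edge of that path and adding the edge $ij$. In
each such $\Gamma$ the vertex $j$ belongs to the first tree. Also
$\Omega^-_m|\pi\rangle=0$ when $I_1$ is empty. By \eqref{eqn:Tree},
$$V=\sum v(\pi_1,\pi_2)\,\omega_{(\pi_1,\pi_2)},\qquad v(\emptyset,\pi_2)=0,$$
where $\pi_1,\pi_2$ are the two paths and the $v(\pi_1,\pi_2)$ are constant vectors.

Now let $\xi_l\to\infty$. Then $\omega_\pi\to0$ unless $l$ ends a path, in which case
the limit is the function of the chain with $l$ removed. Let $\Psi'$ be the sum
formed without the vertex $l$, and let $f=f_{b_l}\otimes1+1\otimes f_{b_l+m}$. The
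left side tends to $\Omega^-_mf\Psi'$. By induction and \eqref{eqn:Weight}, the right
side tends to
$$f\,\Omega_m^-\Psi'+\big([e_{b_l},f_{b_l}]\otimes f_{b_l+m}\big)\Psi',$$
where the second term comes from $j=l$. The commutation relations of the matrix units
give $[\Omega_m^-,f]=[e_{b_l},f_{b_l}]\otimes f_{b_l+m}$. So $V\to0$, that is,
$v(\pi_1l,\pi_2)+v(\pi_1,\pi_2l)=0$. Induction on the length of $\pi_1$ gives $V=0$.
\end{proof}

\subsection{Two inner products}
Define $C(x)\in\cF_k[x]$ by
\begin{gather*}
C(x)=\sum_{\mu,\nu}C_{\mu\nu}\prod_{\square\in\mu}(1-xq^{\ct(\square)})
\prod_{\square\in\nu}(1-xQq^{\ct(\square)})\;|\mu,\nu\rangle,\\
C_{\mu\nu}=(-1)^{|\nu|}s_{\mu'}(q^\rho)s_\nu(q^\rho)\prod_m(1-Qq^m)^{-n_m}.
\end{gather*}

\begin{lemma}\label{lm:Overlap}
We have
$$(\Psi,C(x))=[1]^{-k}\,\Phi\prod_i(1-xy_i),\qquad(\Psi^\vee,C(0))=[1]^{-k}\,\Phi.$$
\end{lemma}

\begin{proof}
Put $\Phi_x=[1]^{-k}\Phi\prod_i(1-xy_i)$. We first show that $\Phi_x$ is a linear
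combination of the $\omega_\Gamma$. By Cauchy's formula,
$\Delta(y)=\det\big((1-q)y_i/(y_i-qy_j)\big)$. Together with partial fractions, this
writes $\Phi_x$ as a combination of products
$$\prod_i\frac{y_i}{y_i-\epsilon_i}\prod_{\sigma(i)\ne i}\frac{y_i}{y_i-qy_{\sigma(i)}},
\qquad\epsilon_i\in\{1,Q\},\quad\sigma\in S_k.$$
Regard the denominators as the edges of a graph in which the two roots are
identified. For any spanning tree, $\prod_iy_i$ divided by the linear forms of its
edges is a multiple of some $\omega_\Gamma$. The first product has this form.
Multiply in the other factors one at a time. Each new edge closes a cycle through
$i$. If the cycle avoids the root, it is a cycle of $\sigma$, and its forms span all
linear functions of its variables because $q^l\ne1$ for $l>0$. If it passes through
the root, its forms have no common zero because $q^l\notin\{1,Q^{\pm1}\}$ for $l>0$,
and they span all affine functions of its variables. In both cases the new numerator
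$y_i$ is a combination of the forms of the cycle. Cancelling, we again obtain
spanning trees.

By \eqref{eqn:Tree} we now have $\Phi_x=\sum_\pi(\Res_\pi\Phi_x)\,\omega_\pi$. To
compute the residues, use
$$\frac1{y-1}\prod_{\square\in\nu}
\frac{(y-q^{\ct(\square)})^2}{(y-q^{\ct(\square)+1})(y-q^{\ct(\square)-1})}
=\frac{\prod_{\square\text{ removable}}(y-q^{\ct(\square)})}
{\prod_{\square\text{ addable}}(y-q^{\ct(\square)})}.$$
By the hook formula, the residue at an addable box is
$[1]\,s_{\nu\cup\square}(q^\rho)/s_\nu(q^\rho)$. So $\Res_\pi\Phi_x=0$ unless each path
builds a partition box by box, that is, unless $|\pi\rangle\neq0$. Suppose
$|\pi\rangle=|\mu,\nu\rangle$. The three factors of \eqref{eqn:Split} then contribute
$$[1]^{|\mu|}q^{-\kappa_\mu/2}s_\mu(q^\rho),\qquad(-[1])^{|\nu|}s_\nu(q^\rho),\qquad
\prod_m(1-Qq^m)^{-n_m}.$$
Since $q^{-\kappa_\mu/2}s_\mu(q^\rho)=s_{\mu'}(q^\rho)$, we get
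$\Res_\pi\Phi_x=(|\pi\rangle,C(x))$. This proves the first identity.

Inverting $y$, $q$ and $Q$ multiplies $\Phi$ by $Q^k$. Hence $\Phi_0$ is also a
combination of the $\omega^\vee_\pi$, and its coefficients are again $\Res_\pi\Phi_0$.
\end{proof}

Give the edge from $i$ to its parent the weight $\delta_{a_i,0}$ if $i^-$ is a root,
and $-A(a_i-a_{i^-})$ otherwise. Let $\wt(\Gamma)$ be the product of these weights.
Summing over colored forests, put
$$K(y,y')=\sum_\Gamma\wt(\Gamma)\,\omega_\Gamma(y)\,\omega^\vee_\Gamma(y').$$

\begin{lemma}\label{lm:Shapovalov}
We have $(\Psi(y),\Psi^\vee(y'))=\sum_{\sigma\in S_k}K(y,\sigma y')$.
\end{lemma}

\begin{proof}
By \eqref{eqn:Tree}, $K=\sum\wt(\pi,\pi')\,\omega_\pi(y)\,\omega^\vee_{\pi'}(y')$. Here
$\wt(\pi,\pi')=0$ unless the two chains have the same $I_1,I_2$ and colors, and then
$$\wt(\pi,\pi')=\prod_i\Big(\delta_{a_i,0}-\sum_jA(a_i-a_j)\Big),$$
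where $j$ runs over the non-root vertices preceding $i$ on its path in both chains.
To compute $(|\pi\rangle,|\pi'\rangle)$, transpose the last $f_a$ of a path of $\pi$
and commute $e_a$ through the corresponding path of $\pi'$. By \eqref{eqn:Weight}
this matches the last vertex with a vertex of $\pi'$ of the same color, and produces
one factor of the above product. Repeating, we get
$(|\pi\rangle,|\pi'\rangle)=\sum_\sigma\wt(\pi,\sigma\pi')$, where $\sigma$ relabels
the vertices.
\end{proof}

\section{Bethe Equations and Eigenvectors}\label{sec:Bethe}

The \emph{Bethe equations} are $G_i=c$ for $1\le i\le k$, where
\begin{equation}\label{eqn:Bethe}
\begin{split}
G_i=y_i\partial_{y_i}\log\Phi={}&1-\frac{y_i}{y_i-1}-\frac{y_i}{y_i-Q}\\
&+\sum_{j\ne i}\Big(\frac{2y_i}{y_i-y_j}-\frac{y_i}{y_i-qy_j}-\frac{y_i}{y_i-q^{-1}y_j}\Big).
\end{split}
\end{equation}
Let $\cB_k$ be the set of solutions in an algebraic closure of $\bQ(c,q,Q)$, up to
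permutation, with $y_i\notin\{0,1,Q\}$ and $y_i\notin\{y_j,qy_j\}$ for $i\neq j$. Put
$\Hess(y)=\det(y_j\partial_{y_j}G_i)$.

\begin{theorem}\label{thm:Bethe}
For $y\in\cB_k$, the vectors $\Psi(y)$ and $\Psi^\vee(y)$ are eigenvectors of $H^*$
and $H$ respectively, with eigenvalue $\varepsilon(y)=\sum_iQ/(Q-y_i)$. The map
$\varepsilon$ is a bijection from $\cB_k$ onto the set of $\dim\cF_k$ distinct
eigenvalues of $H$. Moreover,
$$(\Psi(y),\Psi^\vee(y))=\Hess(y)\ne0.$$
\end{theorem}

\begin{proof}
The first two factors of \eqref{eqn:Split} are unchanged when $Q$ and the $y_j$,
$j\in I_2$, are scaled together. Hence for every colored chain,
$$\sum_m\sum_{i,j}\frac{\gamma_{ij}\,\xi_j}{\xi_i-\xi_j}
=-\Big(Q\partial_Q+\sum_{j\in I_2}y_j\partial_{y_j}\Big)\log\Phi
=\varepsilon(y)-\sum_{j\in I_2}G_j.$$
By \eqref{eqn:H} and Lemma \ref{lm:Exchange},
$$(H^*-\varepsilon(y))\Psi=\sum_{I_2}\Psi_{I_2}\sum_{j\in I_2}(c-G_j),$$
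where $\Psi_{I_2}$ is the part of $\Psi$ with the given $I_2$. The same identity holds
for $H$ and $\Psi^\vee$. The cancellation of poles noted in Section
\ref{sec:Forests} preserves $I_2$, so each $\Psi_{I_2}$ is regular at $y\in\cB_k$, and
the right side vanishes there.

By Lemma \ref{lm:Overlap} the two vectors are nonzero, and the line through $\Psi(y)$
determines $\prod_i(1-xy_i)$. The eigenvalues of $H$ are simple by Lemma
\ref{lm:Irreducible}, so $\varepsilon$ is injective. They are also Galois conjugate, so
$\varepsilon$ is surjective as soon as $\cB_k$ is not empty. To find one solution, put
$y_0=q^{-1}$ and introduce coordinates $v_j$ by $y_j/(y_j-qy_{j-1})=cv_j$. The
equations become
$$v_{j+1}-v_j=1+O(c^{-1}),\qquad v_{k+1}=0.$$
At $c=\infty$ they have the nondegenerate solution $v_j=j-k-1\ne0$. By Hensel's lemma
it lifts to $\bQ(q,Q)[[c^{-1}]]$, and the lift satisfies the inequalities defining
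$\cB_k$. By the Nullstellensatz, $\cB_k\ne\emptyset$.

It remains to compute the norm. For $j\neq i$ put
\begin{gather*}
m_{ij}=-\sum_{a=-1}^1\frac{A(a)\,q^ay_iy_j'}{(y_i-q^ay_j)(y_i'-q^ay_j')},\\
m_{io_1}=\frac{y_i}{(y_i-1)(y_i'-1)},\qquad m_{io_2}=\frac{Qy_i}{(y_i-Q)(y_i'-Q)}.
\end{gather*}
By the matrix-tree theorem, $K(y,y')=\det J(y,y')$, where the $k\times k$ matrix $J$ has
$J_{ij}=-m_{ij}$ and $J_{ii}=m_{io_1}+m_{io_2}+\sum_{j\ne i}m_{ij}$. Subtracting term
by term in \eqref{eqn:Bethe} gives
$$\sum_jJ_{ij}\Big(\frac{y_j}{y'_j}-1\Big)=\frac{y_i}{y_i'}\big(G_i(y)-G_i(y')\big).$$
Letting $y'\to y$, we find $K(y,y)=\Hess(y)$. If $y\ne y'$ are two ordered solutions,
then $J$ has a kernel and $K(y,y')=0$. So only $\sigma=1$ contributes in Lemma
\ref{lm:Shapovalov}. The result is nonzero because it pairs the left and right
eigenvectors of a simple eigenvalue.
\end{proof}

\section{Degeneration on Moduli Spaces of Stable Maps to Ruled Surfaces}
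\label{sec:Degeneration}

\subsection{Local invariants}
For a smooth projective surface $X$ and $\beta\ne0$, define
$$N_{g,\beta}=\int_{[\Mbar_{g,0}(X,\beta)]^{vir}}
c_{g-1-K_X\cdot\beta}(-R\pi_*\ev^*K_X),\qquad
Z(X)=\exp\sum_{g,\beta}N_{g,\beta}\lambda^{2g-2}t^\beta,$$
where $\pi$ and $\ev$ are the universal curve and map. These are the residue
invariants of $K_X$ for the torus scaling its fibers. They are deformation invariant.
For Fano $X$ they are the usual local invariants.

Let $B$ be a curve of genus $h$ and $L$ a line bundle of degree $d$ on it. The surface
$\bP(L\oplus\cO)$ has sections $B_1,B_2$ with normal bundles $L,L^{-1}$. Let
$X_{h,d,r}$ be its blowup at $r$ distinct points of $B_1$, with exceptional curves
$E_l$ and general fiber $F$. We keep the name $B_1$ for the strict transform, and put
$$t^\beta=z^{\beta\cdot F}Q^{\beta\cdot B_2}\prod_{l=1}^rx_l^{\beta\cdot E_l}.$$
This monomial determines $\beta$. Every surface of Kodaira dimension $-\infty$ other
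than $\bP^2$ is an iterated blowup of a $\bP^1$-bundle. Moving the centers and
splitting the bundle, we see that it is deformation equivalent to some $X_{h,d,r}$.

On $X=X_{h,d,r}$ consider $\cN=\omega_{X/B}\otimes M$, where $M$ is a line bundle on
$B$. A two-dimensional torus $T$ acts, scaling $M$ with weight $w$ and $L$ with weight
$-cw$. We integrate $e_T(-R\pi_*\ev^*\cN)$, and by homogeneity we set $w=1$. For
$M=K_B$ this defines the equivariant partition function $Z^T(X)$. The moduli spaces of
maps to $X$ are proper, so its coefficients are regular at $c=0$, and
\begin{equation}\label{eqn:c0}
Z^T(X)|_{c=0}=Z(X).
\end{equation}

\subsection{The field theory}
The total space of $\cN|_F$ is $S=T^*\bP^1$. Its tangent weights at the fixed points on
$B_1$ and $B_2$ are $(-c,1+c)$ and $(c,1-c)$. Let $S_1,S_2\subset S$ be the cotangent
fibers at these points. We use the basis
$$\theta_1=-[S_1],\qquad\theta_2=-[S_1]-[F]$$
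of localized $H^*_T(S)$. The restrictions of $\theta_1$, $\theta_2$ and $[S_2]$ to the
fixed points are $(c,0)$, $(-1,c-1)$ and $(0,c)$. Therefore
\begin{equation}\label{eqn:Theta}
\begin{gathered}
{[F]}=\theta_1-\theta_2,\qquad\int_F\theta_1=-1,\qquad\int_F\theta_2=1,\\
[S_2]\,\theta_1=0,\qquad[S_2]\,\theta_2=\theta_1+c\,\theta_2.
\end{gathered}
\end{equation}
Define $p_m(\theta)$, linearly in $\theta$, by
$p_m(\theta_\alpha)=-\sqrt{-1}\,p^\alpha_m$.

Consider possibly disconnected stable maps of degree $k$ over $B$, relative to a smooth
fiber, with no connected component of degree zero over $B$. For contact orders $\eta$,
push the twisted virtual class forward to $H_T^*(S)^{\otimes l(\eta)}$, apply
$p_{\eta_1}\cdots p_{\eta_{l(\eta)}}$, and sum with weight
$\lambda^{2g-2+l(\eta)}z^{-k}t^\beta/|\Aut\eta|$. The result is a vector in $\cF_k$.
When $B=\bP^1$ we call it a \emph{cap}. Several relative fibers give tensors in the same
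way. The degeneration formula \cite{Li} glues these tensors by the Wick pairing
$\langle\;,\;\rangle$ determined by
$\langle p_m(\theta),p_m(\theta')\rangle=m\int_S\theta\theta'$. By \eqref{eqn:Theta},
\begin{equation}\label{eqn:Pairing}
\langle v,v'\rangle=(v,v')\quad\text{whenever $v'$ is a polynomial in the }p_m([F]).
\end{equation}

As in \cite{BP} and \cite[\S4]{Mau}, the theory of $S\times\bP^1$ relative to three
fibers makes $\cF_k$ a commutative Frobenius algebra over $\bC(c)((\lambda))((Q))$. Let
$\sigma$, $\tau$ and $b(x)$ be the caps for which $(d,\deg M,r)$ is $(1,0,0)$, $(0,1,0)$
and $(0,0,1)$. We may degenerate $B$, distributing the degrees of $L$ and $M$ and the
blown up points among the components as we like. The divisors $B_2$ and $E_l$ extend over
such a family, so the weights $t^\beta$ are compatible with gluing. It follows that
$\sigma$ and $\tau$ are invertible and that the general cap is
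$\sigma^d\tau^{\deg M}\prod_lb(x_l)$.

Write $Z^T(X_{h,d,r})=Z_{\rm fib}\cdot(1+\sum_{k\ge1}Z^T_kz^k)$, where $Z_{\rm fib}$ is
the contribution of the classes with $\beta\cdot F=0$. If $\cF_k$ is semisimple, with
characters $\chi$ and idempotents $e_\chi$ over an algebraic closure, then gluing gives
\begin{equation}\label{eqn:TQFT}
Z^T_k=\sum_\chi\langle e_\chi\tau^{-1},\tau^{-1}\rangle^{1-h}\,
\chi(\sigma)^d\prod_{l=1}^r\chi(b(x_l)).
\end{equation}

\begin{lemma}\label{lm:Divisor}
For $q=e^{\sqrt{-1}\lambda}$, the operator $H$ is multiplication by an element of
$\cF_k$.
\end{lemma}

\begin{proof}
Consider $S\times\bP^1$ relative to two fibers, with one interior insertion of
$[S_2]\times[\mathrm{pt}]$. By degeneration it defines a multiplication operator.
Components without the insertion contribute the identity. By rigidification, the
component with the insertion contributes a rubber invariant with insertion $[S_2]$. Let
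$j[F]$ be its class in $S$.

If $j=0$, the divisor equation leaves only the totally ramified genus zero covers. They
give the derivation $p_m(\theta)\mapsto m\,p_m([S_2]\theta)$, which by
\eqref{eqn:Theta} is the first line of \eqref{eqn:Hboson}.

If $j>0$, the divisor equation gives $j$ times the connected rubber invariant. This was
evaluated by Maulik \cite[\S\S3--4]{Mau}. With the weight
$\lambda^{2g-2+l(\eta)+l(\eta')}$, and for contact orders $\eta,\eta'$ carrying divisor
classes, the rubber series is
$$\frac{w}{|\Aut\eta|\,|\Aut\eta'|}\cdot\frac1{j\,(2\sin\frac{j\lambda}2)^2}
\prod_{(m,\theta)}\Big(\frac{2\sin\frac{jm\lambda}2}{m}\int_F\theta\Big),$$
where the product is over the weighted parts of $\eta$ and $\eta'$. So each part
contributes $\frac2m\sin\frac{jm\lambda}2=-\sqrt{-1}\,[jm]/m$ times $p_m([F])$ or its
adjoint for $\langle\;,\;\rangle$. By \eqref{eqn:Theta} these two operators are
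$-\sqrt{-1}(\beta^1_{\mp m}-\beta^2_{\mp m})$. Summing over $j$, $\eta$ and $\eta'$ gives
the second line of \eqref{eqn:Hboson}.
\end{proof}

\subsection{Three caps}
We recall the relative form of \eqref{eqn:Iqbal}. Suppose $X\to\bP^1$ is toric, $F$ is
an invariant smooth fiber, and $\deg M=-1$, so that $\cN=K_X+F$. Let
$l_0=B_1,l_1,\dots,l_n=B_2$ be the other invariant curves and put $s_i=l_i^2$. Use the
two-dimensional torus that preserves the logarithmic volume form on the total space of
$\cN$. For this torus, $\theta_1$ and $-\theta_2$ are the summands of $[F]$ supported at
the two fixed points. By the gluing rule \cite[Theorem 7.5, Corollary 7.6]{LLLZ} and the
two-leg vertex \cite{LLZ}, the relative partition function, with components of degree
zero over $B$ included, is
\begin{equation}\label{eqn:Relative}
\sum_{\nu_0,\dots,\nu_n}\prod_{i=0}^nq^{s_i\kappa_{\nu_i}/2}
\big((-1)^{s_i}t^{l_i}\big)^{|\nu_i|}\prod_{i=1}^n\cW_{\nu_{i-1},\nu_i}\cdot
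(-1)^{|\nu_n|}\,|\nu_0',\nu_n\rangle.
\end{equation}
That is, each free end carries its Schur function evaluated at
$p_m=(-1)^{m-1}\sqrt{-1}\,p_m(\theta)$, where $\theta$ is the corresponding summand of
$[F]$. The signs agree with the Calabi--Yau cap of \cite{BP}, which holds for any torus:
a curve $l$ with normal bundle $\cO(-1)\oplus\cO$ that meets $S$ once contributes
\begin{equation}\label{eqn:CYcap}
\exp\sum_{m\ge1}\frac{(-1)^{m-1}\,t^{ml}}{2m\sin\frac{m\lambda}2}\,p_m(\theta),
\end{equation}
where $\theta$ is the class of the line in $S$ in the trivial normal direction.

\begin{lemma}\label{lm:Caps}
For all $c$ we have $\tau^{-1}=C(0)$ and $\tau^{-1}b(x)=C(x)$, and
$\tau^{-1}\sigma^{-1}$ is the coefficient of $x^k$ in $C(x)$. The vector $C(0)$ is a
polynomial in the $p_m([F])$. Furthermore,
\begin{equation}\label{eqn:Zfib}
Z_{\rm fib}=\exp\sum_{m\ge1}\frac{(2-2h)Q^m-\sum_{l=1}^r(x_l^{-m}+Q^mx_l^m)}{m[m]^2}.
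\end{equation}
\end{lemma}

\begin{proof}
The three caps come from the toric surfaces $X_{0,0,0}$, $X_{0,0,1}$ and $X_{0,-1,0}$
with $\cN=K_X+F$. We work with the full three-dimensional torus. In each case
$-\cN\cdot l_i=2+s_i-F\cdot l_i$ is positive, except that it vanishes on $B_1$ when
$B_1^2=-1$. The multiples of that curve contribute \eqref{eqn:CYcap} with
$\theta=[S_1]$. For a connected stable map in any other class, the pullback of $\cN$ has
no sections. The twisted virtual class is then a nonlocalized class of dimension
$l(\eta)$ on a proper space. Its pushforward to $F^{l(\eta)}$ is a rational multiple of
the fundamental class. So the coefficients of the caps as polynomials in the
$p^\alpha_m$ do not depend on the weights, and we may compute them by
\eqref{eqn:Relative}. For $\tau^{-1}$ only $[F]$ occurs.

For $X_{0,0,1}$ the $s_i$ are $-1,-1,-1,0$ and the $t^{l_i}$ are $zx,\,x^{-1},\,Qx,\,z$.
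Put $\nu_0=\mu'$, $\nu_3=\nu$, $U=q^{\mu'+\rho}$ and $V=q^{\nu+\rho}$. As in \cite{IK}, we
sum over $\nu_1,\nu_2$ by the Cauchy identities, using the last expression in
\eqref{eqn:W} for $\cW_{\nu_1,\nu_2}$. The coefficient of
$z^{|\mu|+|\nu|}|\mu,\nu\rangle$ becomes
\begin{multline*}
(-x)^{|\mu|}q^{\kappa_\mu/2}\,(-1)^{|\nu|}s_{\mu'}(q^\rho)s_\nu(q^\rho)\\
\cdot\exp\sum_{m\ge1}\frac1m\Big(Q^mp_m(U)p_m(V)
-\frac{x^{-m}p_m(U)+Q^mx^mp_m(V)}{[m]}\Big).
\end{multline*}
By \eqref{eqn:pm} and \eqref{eqn:nm}, this is the corresponding coefficient of $C(x)$
times the degree zero factor $\exp\sum_m(Q^m-x^{-m}-Q^mx^m)/(m[m]^2)$. The other two
surfaces have one inner edge, with $s_1=0$ and $t^{l_1}=Q$, and $(s_0,s_2)$ is $(0,0)$ or
$(-1,1)$. The Cauchy identity gives $C(0)$ and the top coefficient of $C(x)$
respectively, each with the degree zero factor $\exp\sum_mQ^m/(m[m]^2)$.

The degree zero factors are multiplicative under degeneration. The connected invariants
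of $S\times B$ in fiber classes vanish, because they are numbers and are divisible by $w$
\cite[\S2.2]{Mau}. So the three factors above give \eqref{eqn:Zfib}.
\end{proof}

\section{Proof of the Formula for Rational and Ruled Surfaces}\label{sec:Main}

For $k\ge1$ define
\begin{equation}\label{eqn:Zk}
Z_k(c)=\sum_{y\in\cB_k}\left(\frac{[1]^{2k}\Hess(y)}{\Phi(y)^2}\right)^{h-1}
\prod_{i=1}^k\Big((-y_i)^{-d}\prod_{l=1}^r(1-x_ly_i)\Big).
\end{equation}
By Theorem \ref{thm:Bethe}, the number of terms is the number of pairs of partitions of
total size $k$. The sum is Galois invariant, so it lies in
$\bQ(c,q,Q)[x_1,\dots,x_r]$. We expand it at $Q=0$ and put $q=e^{\sqrt{-1}\lambda}$.

\begin{theorem}\label{thm:Main}
Let $X\ne\bP^2$ be any smooth projective surface of Kodaira dimension $-\infty$, and
identify its curve classes with those of a deformation equivalent $X_{h,d,r}$.
\begin{enumerate}
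\item[(a)] Each $Z_k(c)$ is regular at $c=0$, and with $Z_{\rm fib}$ as in
\eqref{eqn:Zfib},
$$Z(X)=Z_{\rm fib}\cdot\Big(1+\sum_{k\ge1}Z_k(0)\,z^k\Big).$$
\item[(b)] The equivariant partition function $Z^T(X_{h,d,r})$ is given by the same
formula with $Z_k(c)$ in place of $Z_k(0)$.
\item[(c)] Each $Z_k(c)$ is regular at $c=\infty$, and
$$Z_k(\infty)=\sum_{|\mu|+|\nu|=k}C_{\mu\nu}^{2-2h}
\prod_y\Big((-y)^{-d}\prod_{l=1}^r(1-x_ly)\Big),$$
where $y$ runs over $q^{\ct(\square)}$ for $\square\in\mu$ and $Qq^{\ct(\square)}$ for
$\square\in\nu$.
\end{enumerate}
\end{theorem}

In (a) the value $c=0$ is substituted after summing over $\cB_k$. The invariants of
$\bP^2$ are those of $X_{0,1,0}$ in the classes with $\beta\cdot B_2=0$, by \cite{Hu}.

\begin{proof}
By Lemmas \ref{lm:Divisor} and \ref{lm:Irreducible}, the algebra $\cF_k$ has an element
whose multiplication operator $H$ has distinct eigenvalues. So $\cF_k$ is semisimple, and
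its idempotents act as the spectral projectors of $H$. By Theorem \ref{thm:Bethe}, the
characters are indexed by $y\in\cB_k$, and for $a,v\in\cF_k$,
$$e_y\,v=\frac{(\Psi(y),v)}{\Hess(y)}\,\Psi^\vee(y),\qquad
(\Psi(y),av)=\chi_y(a)\,(\Psi(y),v).$$
Take $v=\tau^{-1}=C(0)$. Lemmas \ref{lm:Caps} and \ref{lm:Overlap} give
$$\chi_y(b(x))=\prod_i(1-xy_i),\qquad\chi_y(\sigma^{-1})=\prod_i(-y_i).$$
Using \eqref{eqn:Pairing} as well, they give
$$\langle e_y\tau^{-1},\tau^{-1}\rangle=(e_yC(0),C(0))
=\frac{\Phi(y)^2}{[1]^{2k}\Hess(y)}.$$
Substituting into \eqref{eqn:TQFT} proves (b).

Write $Z_k(c)=U/V$ with coprime polynomials $U,V$. Then $U=VZ_k^T$, and the coefficients
of the series $Z^T_k$ are regular at $c=0$. If $c$ divided $V$, it would also divide $U$.
So $Z_k(c)$ is regular at $c=0$, and setting $c=0$ in $U=VZ_k^T$ gives
$Z_k(0)=Z^T_k|_{c=0}$. Now (a) follows from \eqref{eqn:c0} and deformation invariance.

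The structure constants of $\cF_k$ are homogeneous of degree $k$ in the weights. So as
$c\to\infty$, the product multiplied by $c^{-k}$ tends to the product of the theory with
$w=0$. In that theory the terms of positive degree in $Q$ vanish \cite[\S4]{Mau}. What
remains is two copies of the antidiagonal theory of local curves, whose idempotents are
proportional to the Schur functions \cite{BP}. Thus in the limit all multiplication
operators are diagonal in the basis $|\mu,\nu\rangle$, and $C(0)$ is invertible because
no $C_{\mu\nu}$ vanishes.

Multiplication by $b(x)=\sum_y\chi_y(b(x))e_y$ is a matrix of rational functions, and
$C(0)\,b(x)=C(x)$. Clearing denominators as before, we see that this matrix is regular at
$c=\infty$. Its limit is diagonal, with the distinct entries
$$\prod_{\square\in\mu}(1-xq^{\ct(\square)})\prod_{\square\in\nu}(1-xQq^{\ct(\square)}).$$
Hence the solutions $y$ can be labelled by the pairs $(\mu,\nu)$ so that they tend to the
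points listed in (c), and $e_y$ tends to the coordinate projector onto
$|\mu,\nu\rangle$. Then $(e_yC(0),C(0))\to C_{\mu\nu}^2$, which proves (c).
\end{proof}

\section{Examples}\label{sec:Examples}

\subsection{The toric Fano case}
Apart from $\bP^2$, the toric Fano surfaces are the $X_{0,d,r}$ with $(d,r)$ equal to
$(0,0)$, $(1,0)$, $(1,1)$ or $(1,2)$. For these the moduli spaces of maps to $K_X$ are
proper, so $Z_k(c)$ is independent of $c$ and $Z_k(0)=Z_k(\infty)$. In
\eqref{eqn:Iqbal}, put $\mu'$ on $B_1$ and $\nu$ on $B_2$, and sum over the partitions on
the two invariant fibers as in Lemma \ref{lm:Caps}. The result is
$Z_{\rm fib}(1+\sum_kZ_k(\infty)z^k)$. So here Theorem \ref{thm:Main} reduces to Zhou's
theorem.

\subsection{Degree one and the local $\bF_3$ case}\label{sec:F3}
For $k=1$ and $c=0$ the Bethe equation is $y^2=Q$. So for all $h,d,r$,
$$Z_1(0)=\sum_{y=\pm\sqrt Q}\big(2[1]^2\,y(1-y)^2\big)^{h-1}(-y)^{-d}\prod_{l=1}^r(1-x_ly).$$
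For the Hirzebruch surface $\bF_3=X_{0,3,0}$ we get
$$Z_1(0)=\frac{Q^{-2}+Q^{-1}}{(2\sin\frac\lambda2)^2(1-Q)^2},\qquad
Z_1(\infty)=\frac{Q^{-3}+1}{(2\sin\frac\lambda2)^2(1-Q)^2}.$$
The second expression is the one given by \eqref{eqn:Iqbal}. The class $B_2+F$ has
monomial $zQ^{-2}$ and deforms to the exceptional class of $\bF_1$, so its genus zero
invariant is $1$. The first expression gives $1$ and the second gives $2$. Thus
\eqref{eqn:Iqbal} fails on $\bF_3$, even in a class with $K_X\cdot\beta<0$.

\subsection{Degree two with many blowups}
For $k=2$ and $c=0$ there are five solutions, all nondegenerate, so we may set $c=0$ term
by term. One is $\{\sqrt Q,-\sqrt Q\}$. The others have $y_1y_2=Q$, and $v=y_1+y_2$ is a
root of
$$P(v)=(v^2-4Q)^2-[1]^2Q\big((1+Q)v-4Q\big).$$
For $\bP^1\times\bP^1$ blown up at $r\ge1$ points, the coefficient of $x_1\cdots x_r$ in
$Z_2(0)$ is
$$\sum_{P(v)=0}\frac{Q\,(-v)^r}{[1]^2\big(v^2-(4+[1]^2)Q\big)(1+Q-v)P'(v)}.$$
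For $r=7$ and $r=10$ this expands as
$$\Big(12\big(2\sin\tfrac\lambda2\big)^{-2}-2\Big)Q^2+O(Q^3),\qquad
\Big(20-2\big(2\sin\tfrac\lambda2\big)^2\Big)Q^3+O(Q^4).$$
The numbers $12$ and $20$ are the classical counts of nodal curves in pencils of bidegree
$(2,2)$ and $(2,3)$. The second surface has $K_X^2=-2$.

More generally, when $g=K_X\cdot\beta+1$ the number $N_{g,\beta}$ is the ordinary
Gromov--Witten invariant of $X$. So \eqref{eqn:Zk} also gives the invariants of virtual
dimension zero of every blowup of the plane, in every genus.

\end{document}
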